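\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand\CC{{\mathbf C}}
\newcommand\T{{\mathbf T}}
\newcommand\TS{{\mathbf S}}
\newcommand{\db}{\ensuremath{\overline\partial}}
\newcommand\eps{\varepsilon}
\newcommand\re{{\rm Re\,}}
\newcommand\im{{\rm Im\,}}

\begin{document}

\title[The $\db$ operator beyond Lipschitz domains]
{Regularity and the $\db$ operator \\ beyond Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\db$ equation can be solved smoothly up to the boundary on a bounded pseudoconvex domain whose boundary is H\"older continuous with exponent close enough to one. If the boundary is H\"older of every order below one, the loss in Sobolev spaces is arbitrarily small. This loss cannot be removed. For every non-Lipschitz modulus of continuity and every $n\ge3$, there is a pseudoconvex chord-arc domain in $\CC^n$, with boundary of that modulus, on which solvability in $W^s$ fails for all $s>0$. On an annulus around it, $\db$ does not have closed range in $L^2$. In $\CC^2$, solvability in $W^1$ and closed range on the annulus both fail for a pseudoconvex domain congruent to the Hartogs triangle.
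\end{abstract}

\maketitle

\noindent{{\sc Mathematics Subject Classification} (2020): 32W05, 35N15.}

\section{\bf Introduction}

H\"ormander's theorem \cite{Hormander65} solves $\db u=f$ in $L^2$ on any bounded pseudoconvex domain, however rough its boundary. Kohn's theorem \cite{Kohn73} requires a smooth boundary and gives more: data in the Sobolev space $W^s$ have a solution in $W^s$, and data smooth up to the boundary have a solution smooth up to the boundary. It is a basic problem to decide how much boundary regularity these conclusions need.

Harrington \cite{Harrington09} obtained a finite range of $s$ for boundaries of finite smoothness, including $s=1$ for $C^2$ boundaries. On Lipschitz domains, small positive $s$ is covered by \cite{BC00, Harrington08}, and Shaw \cite[Problem 3]{Shaw25} asks about $s=1$. Smooth solutions were constructed by Michel and Shaw \cite{MS99} on piecewise smooth domains, and by Dufresnoy \cite{Dufresnoy79} when the closure has well controlled Stein neighborhoods. By duality, the case $s=1$ is tied to the closed range property of $\db$ in $L^2$ on an annulus around the domain \cite{LS13, CLS18}. This property is known for pseudoconvex holes with $C^{1,1}$ boundary \cite{CH21} and for certain product holes \cite{CLS18}.

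Burchard, Flynn, Lu and Shaw \cite{BFLS} went outside the Lipschitz class. They showed that the Hartogs triangle $\T=\{|z|<|w|<1\}$ is a chord-arc domain, so that the usual extension and trace theorems hold on it. They then asked whether $\db$ is solvable in $W^s(\T)$, and whether the $L^2$ Dolbeault cohomology of an annulus around $\T$ is Hausdorff. Behind these problems lies a general question. Chord-arc domains have replaced Lipschitz domains in much of harmonic analysis. Can they, or some other class of non-Lipschitz domains, do so in the Sobolev theory of $\db$?

In this paper we show that the two halves of Kohn's theorem behave differently. Smooth solvability persists beyond the Lipschitz class. It holds on every bounded pseudoconvex domain with $C^\alpha$ boundary, once $\alpha$ exceeds a threshold $\alpha_0<1$ determined by the dimension and the relative size of the boundary charts (Theorem~\ref{th:positive}). If the boundary is $C^\alpha$ for every $\alpha<1$, then data in $W^s$ have solutions in $W^{s'}$ for every $s'<s$. No condition on the neighborhoods of $\overline\Omega$ is needed.

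Solvability without loss does not persist at all. Our main result (Theorem~\ref{th:main}) states that for every modulus of continuity $\omega$ with $\omega(t)/t\to\infty$ as $t\to0$, and every $n\ge3$, there is a bounded pseudoconvex domain $\Omega\subset\CC^n$ with boundary of modulus $\omega$ such that
$$
H^{0,1}_{W^s}(\Omega)\ \text{ is not Hausdorff for any } s>0\,.
$$
Its boundary is smooth away from one circle, and is locally the graph of a function with gradient in VMO. In particular, $\Omega$ is a chord-arc domain. The closed range property fails on every annulus around it (Corollary~\ref{co:annulus}). Thus no modulus weaker than the Lipschitz one is enough for $W^s$ estimates of any positive order, or for closed range on annuli. We know of no earlier example of a bounded pseudoconvex domain in $\CC^n$ for which either property fails.

\smallskip
The paper is organized as follows. Section~2 contains the positive result. Its proof combines the bumping method of Andreotti and Grauert \cite{AG62}, applied to the weight instead of the domain, with a smoothing iteration of Nash--Moser type \cite{Moser61}. Local smoothing is done by inward translation, in the spirit of \cite{Dufresnoy79}.

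Section~3 is devoted to the main result. We place small analytic discs in the boundary, along which the complex tangent plane turns holomorphically until it is almost vertical. Holomorphic functions concentrating on such a disc oscillate much faster near its rim than near its center, and this obstructs Sobolev estimates. The use of functions concentrating on boundary discs goes back to Catlin \cite{Catlin81}.

In Section~4 we work in $\CC^2$. We find a rotation of $\CC^2=\mathbf R^4$ that carries $\T$ to another pseudoconvex domain, for which solvability in $W^1$ and the Hausdorff property of the annulus both fail (Theorem~\ref{th:twin}). We do not decide the problems of \cite{BFLS} for $\T$ itself, but the example shows that they cannot be answered affirmatively from its real geometry and pseudoconvexity alone. Adapting a construction of Sibony \cite{Sibony80} and Forn\ae ss--Sibony \cite{FS91}, we also show that $W^1$ estimates can fail when the boundary is $C^\alpha$ for all $\alpha<1$ (Theorem~\ref{th:spike1}), and that smooth solvability can fail for every non-H\"older modulus (Theorem~\ref{th:spike2}). Section~5 lists what remains open, notably smooth solvability for small H\"older exponents.

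\section{\bf Solving $\db$ on H\"older domains}

\subsection{Boundaries and function spaces}

\begin{definition}
A {\em modulus} is a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. A function $\psi$ {\em has modulus} $\omega$ if $|\psi(x)-\psi(y)|\le\omega(|x-y|)$.

A bounded domain $\Omega\subset\CC^n$ has {\em boundary of modulus} $\omega$ if $b\Omega$ is covered by finitely many open sets (charts), in each of which $\Omega$ is, after a rotation, the region below the graph of a function with modulus $C\omega$. For $\omega(t)=t^\alpha$ we speak of a $C^\alpha$ boundary. The boundary is {\em almost Lipschitz} if the graph functions are $C^\alpha$ for every $\alpha<1$. A number $r>0$ is a {\em chart radius} if every closed ball of radius $3r$ that meets $b\Omega$ lies in a chart.
\end{definition}

For $s\ge0$, let $W^s(\Omega)$ be the space of restrictions of elements of $W^s(\CC^n)$, with the quotient norm $\|\cdot\|_s$. For integer $s$ and uniform domains this is the usual Sobolev space \cite{Jones81}. Likewise $C^\infty(\overline\Omega)$ consists of restrictions of smooth functions on $\CC^n$. We set
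$$
H^{0,q}_{W^s}(\Omega)=\frac{\{f\in W^s_{0,q}(\Omega)\mid \db f=0\}}
{\{f\in W^s_{0,q}(\Omega)\mid f=\db u \text{ for some } u\in W^s_{0,q-1}(\Omega)\}}\,,
$$
and write $H^{0,q}_{L^2}$ when $s=0$. This space is Hausdorff exactly when the denominator is closed. In that case, by the open mapping theorem, every $f$ in the denominator has a solution with $\|u\|_s\le C\|f\|_s$.

We use H\"ormander's theorem in the following form \cite[Theorem 2.2.3]{Hormander65}.

\begin{lemma}\label{le:Hormander}
Let $U$ be a pseudoconvex open subset of the unit ball, and let $-\Phi$ be smooth and plurisubharmonic on $\CC^n$. For every $\db$-closed $f\in L^2_{0,q}(U)$, $q\ge1$, there is a solution of $\db g=f$, depending linearly on $f$, with
$\|e^{\Phi}g\|_{L^2(U)}\le C\|e^{\Phi}f\|_{L^2(U)}$. The constant is absolute.
\end{lemma}

\subsection{Smoothing from the inside}

\begin{lemma}\label{le:smoothing}
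Let $\Omega$ have $C^\alpha$ boundary with chart radius $r$. Let $a>1/\alpha$ and $p\in\CC^n$. There is $t_0>0$ such that, for every integer $k\ge1$ and $0<\eps\le t_0/k$, there is a convolution operator $S$ on $\CC^n$ with the following properties.
\begin{enumerate}
\item Its kernel is smooth, has $L^1$ norm at most $C_k$, and is supported in $B(0,(k+1)\eps)$.
\item $\|Sg\|_l\le C_{k,l}\,\eps^{-al}\|g\|_0$ for $l\ge0$.
\item $\|g-Sg\|_0\le C_k\,\eps^l\|g\|_l$ for $0\le l\le k$.
\item If $g,f\in L^2(\CC^n)$ and $\db g=f$ on $\Omega\cap B(p,3r)$, then $\db Sg=Sf$ on $\Omega\cap B(p,2r)$.
\end{enumerate}
The norms in {\rm(2)} and {\rm(3)} are taken on $\CC^n$.
\end{lemma}

\begin{proof}
Since $a\alpha>1$, there are a unit vector $v$ and $t_0\in(0,1)$ such that
\begin{equation}\label{eq:cusp}
\overline{B(z+tv,t^a)}\subset\Omega\cap B(p,3r)\,,\qquad
z\in\Omega\cap B(p,2r),\ 0<t\le t_0\,.
\end{equation}
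Indeed, take the downward direction of a chart, or any direction if the closed ball of radius $3r$ misses $b\Omega$. Choose $\rho\in C_0^\infty(B(0,1))$ with $\hat\rho(\xi)=1+O(|\xi|^k)$, and set
$$
Sg(z)=\sum_{m=1}^k(-1)^{m-1}\binom km\int g(z+m\eps v-\eps^ay)\,\rho(y)\,dV(y)\,.
$$
The multiplier of $S$ is $\hat\rho(\eps^a\xi)\bigl(1-(1-e^{i\eps v\cdot\xi})^k\bigr)$. It differs from $1$ by at most $C_k\min\{1,|\eps\xi|^k\}$. This gives (1)--(3), and (4) follows from Eq.~\eqref{eq:cusp}.
\end{proof}

\subsection{Global regularity}

\begin{theorem}\label{th:positive}
Let $0<\theta<1$, and let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with $C^\alpha$ boundary and chart radius $r$. There is $\alpha_0<1$, depending only on $n$, $\theta$ and $r/{\rm diam}\,\Omega$, such that the following holds for $\alpha>\alpha_0$ and $1\le q\le n$.
\begin{enumerate}
\item For $s>0$, every $\db$-closed $f\in W^s_{0,q}(\Omega)$ equals $\db u$ for some $u$ with $\|u\|_{\theta s}\le C_s\|f\|_s$.
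\item Every $\db$-closed $f\in C^\infty_{0,q}(\overline\Omega)$ equals $\db u$ for some $u\in C^\infty_{0,q-1}(\overline\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\Omega$ has diameter one and lies in the unit ball. Extend $f$ to $\CC^n$, with at most twice the norm in case (1), and to a test form in case (2).

\smallskip\noindent{\em Weights.}\
Cover the closed unit ball by balls $B(p_i,r)$, $1\le i\le N$. Choose nonnegative $\beta_i\in C_0^\infty(B(p_i,r))$ with sum $1$ on the unit ball, and cutoffs $\chi_i\in C_0^\infty(B(p_i,2r))$ equal to $1$ on $B(p_i,r)$. For small $\gamma\in(0,1]$, the functions
$$
\phi_i=|z|^2-\gamma(\beta_1+\dots+\beta_i)\,,\qquad 0\le i<N,
$$
are plurisubharmonic. Fix $\mu>0$ with $\theta(1+\mu)^3<1-2\mu$, and set
$$
\kappa=(1+\mu\gamma)^{1/N}\,,\qquad a=\kappa^{1/2}\,,\qquad \alpha_0=1/a\,.
$$
Let $\lambda_j=\kappa^j\lambda_0$, with $\lambda_0$ large. For $j=\nu N+i$ with $0\le i<N$, define
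$$
\Phi_j=\lambda_{\nu N}(1-\mu\phi_i)\,.
$$
Then $-\Phi_j$ is plurisubharmonic, and on $\Omega$ we have
\begin{align}
(1-2\mu)\lambda_j\le\Phi_j&\le(1+\mu)\lambda_j\,,\label{eq:size}\\
\Phi_{j+1}&\le\Phi_j\quad\text{outside }B(p_{i+1},r)\,.\label{eq:bump}
\end{align}
For $i<N-1$, Eq.~\eqref{eq:bump} is an equality. For $i=N-1$ it follows from
$(1+\mu\gamma)(1-\mu|z|^2)\le1-\mu|z|^2+\mu\gamma$.
So the weight grows geometrically, although each step raises it only in one ball.

\smallskip\noindent{\em Scales.}\
In case (1) put $s_j=s$. In case (2), $s_j$ will be a sequence with $s_0=1$ that increases to infinity slowly. In both cases we require $s_j\le s_{j+1}\le\kappa^{1/4}s_j$. Define $\eps_j$ by
\begin{equation}\label{eq:eps}
\eps_j^{s_j}=e^{-(1+\mu)\lambda_{j+1}}\,.
\end{equation}
Then $\log(1/\eps_{j+1})\ge\kappa^{3/4}\log(1/\eps_j)$. With $\varrho=\kappa^{-1/4}<1$, it follows that
\begin{equation}\label{eq:lacunary}
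\eps_m^{-a}\le\eps_j^{-\varrho}\,,\qquad m<j\,.
\end{equation}
Let $k_j$ be the least integer with $k_j-\varrho(k_j+1)\ge s_j$. Since $k_j$ and $\lambda_j$ grow at most geometrically, we can fix $\lambda_0$, depending on $s_0$, so that $k_j\eps_j\le t_0$ and $\lambda_j\eps_j\le1$ for all $j$. Here $t_0$ is the smallest of the constants of Lemma~\ref{le:smoothing} for $p_1,\dots,p_N$. Let $S_j$ be the operator of that lemma for $(p_{i+1},k_j,\eps_j)$. Below, $A_j$ denotes constants that depend on $j$ only through $k_j$.

\smallskip\noindent{\em Iteration.}\
We construct test forms $u_j$ on $\CC^n$, and set
$$
f_j=f-\sum_{m<j}\db u_m\,,\qquad Q_j=\|e^{\Phi_j}f_j\|_{L^2(\Omega)}\,.
$$
Each $f_j$ is closed on $\Omega$. Solve $\db g=f_j$ on $\Omega\cap B(p_{i+1},3r)$ by Lemma~\ref{le:Hormander} with weight $\Phi_j$, extend $g$ by zero, and put
$u_j=\chi S_jg$, where $\chi=\chi_{i+1}$. By Eq.~\eqref{eq:size},
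\begin{equation}\label{eq:uj}
\|u_j\|_l\le C_{k_j,l}\,\eps_j^{-al}e^{-(1-2\mu)\lambda_j}Q_j\,.
\end{equation}
Lemma~\ref{le:smoothing}(4) shows that on $\Omega$
$$
f_{j+1}=(1-\chi)f_j-\db\chi\wedge S_jg+\chi\,(f_j-S_jf_j)\,.
$$
The first two terms vanish on $B(p_{i+1},r)$, so Eq.~\eqref{eq:bump} applies on their support. Moreover, $\|e^{\Phi_j}S_jg\|_{L^2(\Omega)}\le A_jQ_j$, by Lemma~\ref{le:smoothing}(1) and $|\nabla\Phi_j|\le C\lambda_j\le C/\eps_j$. For the last term, Lemma~\ref{le:smoothing}(3) and Eqs.~\eqref{eq:lacunary} and \eqref{eq:uj} give
\begin{align*}
\|f_j-S_jf_j\|_0
&\le A_j\Bigl(\eps_j^{s_j}\|f\|_{s_j}+\eps_j^{k_j}\sum_{m<j}\|u_m\|_{k_j+1}\Bigr)\\
&\le A_j\,\eps_j^{s_j}\Bigl(\|f\|_{s_j}+\sum_{m<j}Q_m\Bigr)\,.
\end{align*}
By Eqs.~\eqref{eq:size} and \eqref{eq:eps}, the factor $\eps_j^{s_j}$ cancels the weight $e^{\Phi_{j+1}}$. Hence
\begin{equation}\label{eq:recursion}
Q_{j+1}\le A_j\bigl(\|f\|_{s_j}+Q_0+\dots+Q_j\bigr)\,.
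\end{equation}

\smallskip\noindent{\em Convergence.}\
In case (1), $A_j$ is constant, and $Q_j\le C^{j+1}\|f\|_s$. In case (2), let $s_j\to\infty$ so slowly that $A_j$, $\|f\|_{s_j}$ and $\sup_{l\le k_j}C_{k_j,l}$ are $O(j)$. Then Eq.~\eqref{eq:recursion} gives $\log(1+Q_j)=O(j\log j)$. In both cases $Q_j\le e^{o(\lambda_j)}$, and so $f_j\to0$ in $L^2(\Omega)$.

For $l\le\theta s_j$ we have $\eps_j^{-al}\le e^{\theta(1+\mu)^3\lambda_j}$, because $a\kappa\le(1+\mu)^2$. By Eq.~\eqref{eq:uj} and the choice of $\mu$, the series $u=\sum u_j$ converges in $W^{\theta s}(\CC^n)$ in case (1), with the stated bound, and in every $W^l(\CC^n)$ in case (2). It solves $\db u=f$ on $\Omega$.
\end{proof}

\begin{corollary}\label{co:almost}
Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain with almost Lipschitz boundary, and let $1\le q\le n$. For $0\le s'<s$, every $\db$-closed $f\in W^s_{0,q}(\Omega)$ has a solution with $\|u\|_{s'}\le C\|f\|_s$. If $f$ is smooth up to the boundary, there is a solution that is smooth up to the boundary.
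\end{corollary}

\begin{proof}
The chart radius does not depend on $\alpha$, so Theorem~\ref{th:positive} applies for every $\theta<1$.
\end{proof}

\section{\bf Failure of Sobolev estimates}

\subsection{A family of Hartogs domains}\label{ss:family}

The following construction will serve for three of our examples. Fix a smooth, even, convex function $\sigma$ with $\sigma(t)=|t|/2$ for $|t|\ge1$, and let
$$
M(x,y)=\tfrac12(x+y)+\sigma(x-y)\,.
$$
This regularized maximum preserves plurisubharmonicity, has bounded first and second derivatives, and equals $\max\{x,y\}$ for $|x-y|\ge1$.

Write points of $\CC^n$ as $(z,w)$, with $z=(z_1,z')\in\CC^{n-1}$. When $n=2$ there is no variable $z'$. For $|z|<1$ let
$$
\varphi_0(z)=M\bigl(|z|^2,\,-\tfrac12\log(1-|z|^2)-2\bigr)\,.
$$
It equals $|z|^2$ for $|z|\le\frac12$. For $k\ge1$ put $a_k=4^{-k}$ and $R_k=a_k/16$, and use the rescaled variable
$$
\zeta=(\zeta_1,\zeta')=R_k^{-1}(z_1-a_k,z')\,.
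$$
The balls $\{|\zeta|<4\}$ belonging to different $k$ are disjoint and lie in $\{|z|<\frac12\}$. Given continuous plurisubharmonic functions $\psi_k$ on $\{|\zeta|<4\}$ with $|\psi_k|\le1$, define
$$
\gamma_k(\zeta)=M\bigl(|\zeta|^2,\ 4+\tfrac14|\zeta'|^2+\psi_k(\zeta)\bigr)-|\zeta|^2\,.
$$
This function is nonnegative and vanishes for $|\zeta|\ge3$. Extend it by zero, and set
\begin{equation}\label{eq:domain}
\varphi=\varphi_0+\sum_kR_k^2\,\gamma_k\,,\qquad
\Omega=\bigl\{(z,w)\ \big\vert\ |z|<1,\ |w|<e^{-\varphi(z)}\bigr\}\,.
\end{equation}

\begin{lemma}\label{le:family}
The domain $\Omega$ is bounded and pseudoconvex. In the $k$-th ball, for $|\zeta|\le7/5$,
\begin{equation}\label{eq:flat}
\varphi=\re\ell_k(z_1)+\tfrac14|z'|^2+R_k^2\,\psi_k(\zeta)\,,
\end{equation}
where $\ell_k(z_1)=2a_kz_1-a_k^2+4R_k^2$. If every $\psi_k$ has modulus $\omega$, then $\Omega$ has boundary of modulus $\omega$.
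\end{lemma}

\begin{proof}
In the $k$-th ball, $\varphi$ is the sum of an affine function and $R_k^2(|\zeta|^2+\gamma_k)$. So the partial sums in Eq.~\eqref{eq:domain} are plurisubharmonic, and they converge uniformly. For $|\zeta|\le7/5$ the second argument of $M$ exceeds the first by at least $1$, which gives Eq.~\eqref{eq:flat}.

If $\psi_k$ has modulus $\omega$, then $\gamma_k$ has modulus $C\omega$. By concavity, $R_k^2\gamma_k$ has modulus $CR_k\omega$ as a function of $z$, and these bounds are summable. Near $|z|=1$ the boundary is an ellipsoid. Elsewhere, after a rotation of $w$, it is the graph of
\begin{equation}\label{eq:graph}
\re w=\Gamma(z,\im w):=\bigl(e^{-2\varphi(z)}-(\im w)^2\bigr)^{1/2}\,,
\end{equation}
with $\im w$ small.
\end{proof}

We will check moduli by the following consequence of concavity. If, for some $\delta>0$,
\begin{equation}\label{eq:modulus}
|\psi|\le\tfrac12\,\omega(\delta)\qquad\text{and}\qquad {\rm Lip}\,\psi\le\omega(\delta)/\delta\,,
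\end{equation}
then $\psi$ has modulus $\omega$.

\subsection{Turning the tangent plane along a disc}

For the rest of this section, $n\ge3$ and $\omega(t)/t\to\infty$ as $t\to0$. After decreasing $\omega$, we may assume that $\omega(t)\le t\log(1/t)$ for small $t$.

\begin{lemma}\label{le:tilt}
For every integer $m\ge3$ and every $L>0$ there is a smooth plurisubharmonic function $\psi$ on $\{|\zeta|<4\}$ such that
\begin{enumerate}
\item $\psi=L\,\re(\zeta_1^m\zeta_2)$ near the disc $\{|\zeta_1|\le1,\ \zeta'=0\}$;
\item $|\nabla\psi|^2+|\nabla^2\psi|\le1/|\zeta_2|$;
\item $|\psi|\le1$, and $\psi$ has modulus $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in\CC$, let $\Lambda_0(\xi)=M(\re\xi,\,12\log|\xi|-3)$ if $|\xi|\le3$, and $\Lambda_0(\xi)=12\log|\xi|-3$ if $|\xi|\ge2$. The two definitions agree on the overlap. The function $\Lambda_0$ is smooth and subharmonic, and equals $\re\xi$ for $|\xi|\le1$. It satisfies $|\nabla^j\Lambda_0|\le C(1+|\xi|)^{-j}$ for $j=1,2$. For an integer $J$ and $0<\eps\le1$, put $\eps_i=2^{-i}\eps$ and
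$$
\Lambda(\xi)=\frac LJ\sum_{i=1}^J\eps_i\,\Lambda_0(\xi/\eps_i)\,,\qquad
\psi(\zeta)=\Lambda(\zeta_1^m\zeta_2)\,.
$$
Since $\Lambda(\xi)=L\,\re\xi$ for $|\xi|\le\eps_J$, property (1) holds. Summing the geometric series,
\begin{align*}
|\nabla\Lambda|&\le\frac{CL}J\sum_i\frac{\eps_i}{\eps_i+|\xi|}\le\frac{C_mL}J\,|\xi|^{-1/m}\,,\\
|\nabla^2\Lambda|&\le\frac{CL}J\sum_i\frac{\eps_i}{(\eps_i+|\xi|)^2}\le\frac{CL}J\,|\xi|^{-1}\,.
\end{align*}
For $\xi=\zeta_1^m\zeta_2$ we have $|\nabla\xi|\le C_m|\zeta_1|^{m-1}$ and $|\nabla^2\xi|\le C_m|\zeta_1|^{m-2}$. As $m\ge3$, the chain rule yields
$$
|\nabla\psi|\le\frac{C_mL}J\,|\zeta_2|^{-1/m}\,,\qquad
|\nabla^2\psi|\le\frac{C_mL}J\,|\zeta_2|^{-1}\,,
$$
uniformly in $\eps$. Fix $J$ so large that (2) holds. Finally, $|\nabla\psi|\le C_mL$ for every $\eps$, while $\psi\to0$ uniformly as $\eps\to0$. Choose $\delta$ with $\omega(\delta)/\delta\ge C_mL$, and then $\eps$ so small that $|\psi|\le1$ and Eq.~\eqref{eq:modulus} holds.
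\end{proof}

From now on in this section, $\Omega$ is the domain \eqref{eq:domain}, with $\psi_k$ given by Lemma~\ref{le:tilt} for
$$
m_k=k^2+2\,,\qquad L_k=R_k^{-1}(3/2)^{m_k}\,.
$$
Its boundary has modulus $\omega$, and in particular is almost Lipschitz.

\begin{lemma}\label{le:VMO}
The boundary of $\Omega$ is smooth away from the circle $\{z=0,\ |w|=1\}$. It is locally the graph of a function whose gradient lies in {\rm VMO}, and $\Omega$ is a chord-arc domain.
\end{lemma}

\begin{proof}
The sum defining $\varphi$ is locally finite away from $z=0$. By Lemma~\ref{le:tilt}(2), $|\nabla\gamma_k|^2+|\nabla^2\gamma_k|\le C/|\zeta_2|$, with $C$ independent of $k$. Since $R_k\le|z|$ in the $k$-th ball, the function $\Gamma$ of Eq.~\eqref{eq:graph} satisfies
$$
|\nabla\Gamma|^2+|\nabla^2\Gamma|\le C\bigl(1+|z|/|z_2|\bigr)
$$
near $z=0$. In particular it belongs to $W^{2,1}$ there. The average of $1/|z_2|$ over any ball of radius $\rho$ is at most $C/\rho$. By the Poincar\'e inequality, the mean oscillation of $\nabla\Gamma$ over a ball of radius $\rho$ centered at $(z,\im w)$ is at most $C(\rho+|z|)$. Together with smoothness for $z\ne0$, this shows that $\nabla\Gamma\in{\rm VMO}$.

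A bounded domain that is locally bounded by graphs of functions with gradient in BMO is nontangentially accessible from both sides and has Ahlfors--David regular boundary (see \cite{JK82, HMT10}). It is therefore a chord-arc domain.
\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{prop:no estimate}
Let $0<s\le l$. There is no constant $K$ such that every $\db$-closed $f\in W^l_{0,1}(\Omega)$ equals $\db u$ for some $u$ with $\|u\|_s\le K\|f\|_s$.
\end{proposition}

\begin{proof}
Suppose that $K$ exists. Fix $k$, and write $R=R_k$ and $m=m_k$. We will let a parameter $\tau$ tend to infinity. The constants $c$ and $C$ depend on neither $k$ nor $\tau$, while the terms $o(1)$ and $O(\tau^{-\infty})$ may depend on $k$.

\smallskip\noindent{\em Coordinates.}\
Near $w=1$ we use the coordinate $x=\log w$. This change of variables is independent of $k$, and so alters local Sobolev norms only by fixed factors. Set
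$$
\beta=(3\zeta_1/2)^m\,,\qquad h=x+\ell_k(z_1)+\beta z_2\,.
$$
By Eq.~\eqref{eq:flat} and Lemma~\ref{le:tilt}(1), the disc $\Delta=\{|\zeta_1|\le1,\ z'=0,\ h=0\}$ has a neighborhood $V$ in which $\Omega$ is given by
$$
(z',h)\in D:=\bigl\{\re h+\tfrac14|z'|^2<0\bigr\}\,.
$$
The map $(z,x)\mapsto(z,h)$ preserves volume, and $D$ is invariant under $(z',h)\mapsto(\sqrt\tau z',\tau h)$. For a function $G(z',h)$, write $G_\tau=G(\sqrt\tau z',\tau h)$. The point of the construction is that
\begin{equation}\label{eq:beta}
|\beta|\le1\ \text{ for }|\zeta_1|\le\tfrac12\,,\qquad
|\beta|\ge(9/8)^m\ \text{ for }|\zeta_1|\ge\tfrac34\,.
\end{equation}

\smallskip\noindent{\em The data.}\
Let $F(h)=\exp(-\sqrt{1-h})$. Multiplying $F$ by a cutoff function of $\re h+\frac14|z'|^2$, we obtain a Schwartz function $\Psi(z',h)$ that equals $F(h)$ on $D$. Fix a nonnegative $\chi\in C_0^\infty(\{|\zeta_1|<\frac12\})$ with integral one. Choose $\eta\in C_0^\infty(V)$ equal to $1$ near $\Delta$, and define
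$$
f_\tau=\eta\,\chi(\zeta_1)\,\Psi_\tau\,d\overline z_1\,.
$$
On the support of $f_\tau$ we have $|dh|\le3+C_k|z_2|$, by Eq.~\eqref{eq:beta}. Pass to the variables $(\sqrt\tau z',\tau h)$, in which $z_2$ acquires a factor $\tau^{-1/2}$ and the volume a factor $\tau^{-n}$. In a derivative of order $i$ of $f_\tau$, the only terms of order $\tau^i$ are those in which every derivative falls on the argument $\tau h$. Therefore $\|f_\tau\|_i\le(C+o(1))R\,\tau^{i-n/2}$ for each fixed integer $i\ge0$. By interpolation,
\begin{equation}\label{eq:data}
\|f_\tau\|_s\le(C+o(1))\,R\,\tau^{s-n/2}\,.
\end{equation}

On $\Omega$ we have $\db f_\tau=\chi\Psi_\tau\,\db\eta\wedge d\overline z_1$. The right hand side is supported at a positive distance from $\Delta$, so all its Sobolev norms are $O(\tau^{-\infty})$. Corollary~\ref{co:almost} provides $v_\tau$ with $\db v_\tau=\db f_\tau$ on $\Omega$ and $\|v_\tau\|_l=O(\tau^{-\infty})$. By assumption, there is a function $u$ with
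\begin{equation}\label{eq:u}
\db u=f_\tau-v_\tau\,,\qquad \|u\|_s\le K(C+o(1))\,R\,\tau^{s-n/2}\,.
\end{equation}

\smallskip\noindent{\em The test function.}\
Fix an integer $i\ge s$. Since $F$ is not a polynomial, there is $\Theta_0\in C_0^\infty(D)$ such that $\Theta=\partial_h^i\Theta_0$ satisfies $\int_DF\Theta\,dV=1$. Fix $g\in C_0^\infty(\{|\zeta_1|<1\})$ equal to $1$ for $|\zeta_1|\le\frac34$. For large $\tau$, the function $g(\zeta_1)\Theta_\tau$ has compact support in $\Omega\cap\{\eta=1\}$. Let $\overline Z$ be the vector field $\partial/\partial\overline z_1$ of the coordinate system $(z_1,z',h)$. Integration by parts gives
\begin{equation}\label{eq:pairing}
R^2\tau^{-n}+O(\tau^{-\infty})=\int(\overline Zu)\,g\,\Theta_\tau\,dV=-\int u\,T\,dV\,,
\end{equation}
where $T=R^{-1}(\partial g/\partial\overline\zeta_1)\,\Theta_\tau$.

We estimate $T$ in $W^{-s}$, in the coordinates $(z,x)$. For fixed $z_1$, the function $h$ is affine in $(z',x)$. A frequency $(\xi,\nu)\in\CC^{n-2}\times\CC$ of $\Theta$ becomes the frequency $(\sqrt\tau\xi+\tau\overline\beta\nu e,\ \tau\nu)$ of $\Theta_\tau$, where $e$ is the unit vector in the $z_2$ direction. By Plancherel's theorem,
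$$
\tau^{n+2s}\|\Theta_\tau(z_1,\cdot)\|^2_{-s}
=\int\frac{|\hat\Theta(\xi,\nu)|^2\,dV}
{\bigl(\tau^{-2}+|\tau^{-1/2}\xi+\overline\beta\nu e|^2+|\nu|^2\bigr)^s}\,.
$$
The integrand is dominated by $|\nu|^{-2s}|\hat\Theta|^2$, which is integrable because $\Theta=\partial_h^i\Theta_0$. So the integral is bounded uniformly in $z_1$ and $\tau$, and tends to $C(1+|\beta|^2)^{-s}$ as $\tau\to\infty$. Now $\|T\|_{-s}^2\le\int\|T(z_1,\cdot)\|_{-s}^2\,dV(z_1)$, and $|\zeta_1|\ge\frac34$ on the support of $T$. By Eq.~\eqref{eq:beta} and dominated convergence,
\begin{equation}\label{eq:test}
\|T\|_{-s}\le(C+o(1))\,(9/8)^{-ms}\,\tau^{-s-n/2}\,.
\end{equation}

\smallskip\noindent{\em Conclusion.}\
Since $T$ has compact support in $\Omega$, the last integral in Eq.~\eqref{eq:pairing} is at most $C\|u\|_s\|T\|_{-s}$ in absolute value. Insert Eqs.~\eqref{eq:u} and \eqref{eq:test}, and let $\tau\to\infty$. We obtain
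$$
K\ \ge\ c\,R_k\,(9/8)^{sm_k}\,.
$$
As $R_k=4^{-k-2}$ and $m_k>k^2$, the right hand side is unbounded in $k$. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:main}
Let $n\ge3$, and let $\omega$ be a modulus with $\omega(t)/t\to\infty$ as $t\to0$. There is a bounded pseudoconvex domain $\Omega\subset\CC^n$ with the following properties.
\begin{enumerate}
\item The boundary has modulus $\omega$, is smooth away from one circle, and is locally the graph of a function with gradient in {\rm VMO}. In particular, $\Omega$ is a chord-arc domain.
\item For every $s>0$, the group $H^{0,1}_{W^s}(\Omega)$ is not Hausdorff. In particular, there is a $\db$-closed $f\in W^s_{0,1}(\Omega)$ for which $\db u=f$ has no solution in $W^s(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from Lemmas~\ref{le:family} and \ref{le:VMO}. By Corollary~\ref{co:almost}, every closed form in $W^{2s}_{0,1}(\Omega)$ has a solution in $W^s(\Omega)$. If the group were Hausdorff, these solutions could be chosen with $\|u\|_s\le K\|f\|_s$. This contradicts Proposition~\ref{prop:no estimate}.
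\end{proof}

On this domain the result of Corollary~\ref{co:almost} is exact: data in $W^s$ have solutions in $W^{s'}$ for every $s'<s$, but not always for $s'=s$. We now pass to the complement, by a duality argument of the kind used in \cite{LS13, CLS18}.

\begin{corollary}[\textbf{Annuli}]\label{co:annulus}
Let $\Omega$ be the domain constructed for Theorem~\ref{th:main}, let $\Omega_1\supset\overline\Omega$ be any bounded domain, and put $A=\Omega_1\setminus\overline\Omega$. Then
$$
\db:L^2_{0,n-2}(A)\dashrightarrow L^2_{0,n-1}(A)
$$
does not have closed range. That is, $H^{0,n-1}_{L^2}(A)$ is not Hausdorff.
\end{corollary}

\begin{proof}
Let $\db_c$ be the closure of $\db$ on compactly supported smooth forms on $A$. On $(0,1)$-forms it is, up to the Hodge star, the adjoint of $\db$ on $(n,n-2)$-forms (see \cite[Section 3]{BFLS}). If the corollary were false, $\db_c:L^2_{0,1}(A)\dashrightarrow L^2_{0,2}(A)$ would therefore have closed range.

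Let $f\in W^3_{0,1}(\Omega)$ be closed. By Corollary~\ref{co:almost}, $f=\db u$ with $u\in W^2(\Omega)$. Choose extensions $\tilde u\in W^2$ and $\tilde f\in W^1$, compactly supported in $\Omega_1$, with $\|\tilde f\|_1\le C\|f\|_1$. The form $\tilde f-\db\tilde u$ lies in $W^1(\CC^n)$ and vanishes on $\Omega$. A partition of unity and small outward translations in the charts show that it belongs to $W^1_0(A)$. Hence $\db\tilde f$ lies in the range of $\db_c$, and there is $g$ with
$$
\db_cg=\db\tilde f\,,\qquad \|g\|_0\le C\|f\|_1\,.
$$
Extend $g$ by zero. Then $\tilde f-g$ is a closed $L^2$ form on $\CC^n$. Solve $\db v=\tilde f-g$ in $L^2$ on a large ball. By interior ellipticity, $\|v\|_{W^1(\Omega)}\le C\|f\|_1$, and $\db v=f$ on $\Omega$. This contradicts Proposition~\ref{prop:no estimate} with $s=1$ and $l=3$.
\end{proof}

\section{\bf Dolbeault cohomology in two variables}

\subsection{A necessary condition}

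\begin{lemma}\label{le:necessary}
Let $\Omega\subset\CC^2$ be a bounded domain whose boundary has measure zero. Let $B'\Subset B$ be concentric balls containing $\overline\Omega$, and suppose that $A=B\setminus\overline\Omega$ is connected. If $H^{0,1}_{W^1}(\Omega)=0$, or if $H^{0,1}_{L^2}(A)$ is Hausdorff, then
\begin{equation}\label{eq:necessary}
\|u\|_{L^2(A)}\le C\|\db u\|_{L^2(A)}\qquad\text{for all }u\in C_0^\infty(B')\,.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $H^{0,1}_{W^1}(\Omega)=0$. The Newtonian potential gives a $(0,1)$-form $f$ on $B$ with
$$
\db f=\mathbf 1_A\,\overline u\ d\overline z\wedge d\overline w\,,\qquad
\|f\|_{W^1(B)}\le C\|u\|_{L^2(A)}\,.
$$
This form is closed on $\Omega$. So there is $v\in W^1(\CC^2)$ with $\db v=f$ on $\Omega$ and $\|v\|_1\le C\|u\|_{L^2(A)}$. Integrating by parts, and using that $f-\db v$ vanishes on $\Omega$,
\begin{align*}
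4\|u\|^2_{L^2(A)}&=\Bigl|\int_B\db u\wedge(f-\db v)\wedge dz\wedge dw\Bigr|\\
&\le C\|\db u\|_{L^2(A)}\|u\|_{L^2(A)}\,.
\end{align*}

Suppose instead that $\db$ has closed range on $L^2(A)$. Then $u=h+e$ on $A$, with $h$ holomorphic and $\|e\|_{L^2(A)}\le C\|\db u\|_{L^2(A)}$. By Hartogs' theorem, $h$ extends to $B$. The spherical means of $|h|^2$ increase with the radius, and $h=-e$ on $B\setminus B'$. Hence $\|h\|_{L^2(B)}\le C\|e\|_{L^2(A)}$.
\end{proof}

\subsection{A rotated Hartogs triangle}

Consider
$$
\TS=\bigl\{(z,w)\in\CC^2\ \big\vert\ |z+\overline w|<|z-\overline w|<\sqrt2\,\bigr\}\,.
$$
The orthogonal map $(z,w)\mapsto2^{-1/2}(z+\overline w,\,z-\overline w)$ carries $\TS$ onto $\T$. Thus $\TS$ has all the metric properties established for $\T$ in \cite[Section 2]{BFLS}. The first inequality defining $\TS$ says that $\re(zw)<0$, and the second defines a convex set. So $\TS$ is pseudoconvex. Relaxing these two conditions slightly gives a basis of Stein neighborhoods of $\overline\TS$.

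\begin{theorem}\label{th:twin}
We have $H^{0,1}_{W^1}(\TS)\ne0$. For every ball $B\supset\overline\TS$ centered at the origin, $H^{0,1}_{L^2}(B\setminus\overline\TS)$ is not Hausdorff.
\end{theorem}

\begin{proof}
Put $p=zw$. In the unit ball, $A=B\setminus\overline\TS$ is given by $\re p>0$. Let $\chi\in C_0^\infty(B(0,1))$ equal $1$ on $B(0,\frac12)$, and set
$$
u_\eps=\chi\,E_\eps(p)\,,\qquad E_\eps(p)=\frac{\eps}{(p+\eps)^2}\,.
$$
This function is smooth near $\overline A$, so on $A$ it agrees with an element of $C_0^\infty(B(0,1))$. The integral of $|E_\eps|^2$ over $\{\re p>0\}$ is a finite constant independent of $\eps$.

In the coordinates $(z,p)$, the volume element is $|z|^{-2}dV(z)\,dV(p)$. On the support of $d\chi$, one of $|z|$, $|w|$ lies between $\frac13$ and $1$. By symmetry it follows that $\|\db u_\eps\|_{L^2(A)}\le C$. On the other hand, $\chi=1$ where $4|p|\le|z|\le\frac14$. Hence, for small $\eps$,
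$$
\|u_\eps\|^2_{L^2(A)}\ \ge\ 2\pi\int_{\re p>0,\ |p|<\eps}|E_\eps(p)|^2\log\frac1{16|p|}\,dV(p)
\ \ge\ c\log\frac1\eps\,.
$$
So Eq.~\eqref{eq:necessary} fails, and Lemma~\ref{le:necessary} applies.
\end{proof}

\subsection{Domains with spikes}

We return to the construction of Section~\ref{ss:family}, with $n=2$. We omit the index $k$, and take
$$
\psi=\frac{\eps}{R^2}\log\max\{|P|,\delta\}\,,\qquad P(\zeta)=\zeta^N-1\,,\qquad\delta=e^{-N}\,.
$$
The integer $N$ and the number $\eps>0$ will depend on $k$. On $\{|\zeta|<4\}$ we have $|\psi|\le2N\eps/R^2$ and ${\rm Lip}\,\psi\le2N\eps/(R^2\delta)$. By Eq.~\eqref{eq:modulus}, $\psi$ is bounded by $1$ and has modulus $\omega$, provided that
\begin{equation}\label{eq:spike modulus}
4N\eps/R^2\le\min\{1,\omega(e^{-N})\}\,.
\end{equation}
Put $W=we^{\ell_k(z)}$. By Eq.~\eqref{eq:flat}, over the disc $|\zeta|\le7/5$ the domain $\Omega$ is given by
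\begin{equation}\label{eq:spike}
t:=|W|^{-1/\eps}>\max\{|P|,\delta\}\,.
\end{equation}
The constants below are independent of $k$ and $N$.

\begin{theorem}\label{th:spike1}
There is a bounded pseudoconvex domain $\Omega\subset\CC^2$ with almost Lipschitz boundary such that $H^{0,1}_{W^1}(\Omega)\ne0$ and $H^{0,1}_{L^2}(B(0,4)\setminus\overline\Omega)$ is not Hausdorff.
\end{theorem}

\begin{proof}
Let $\omega$ be a modulus equal to $x\exp(3\sqrt{\log(1/x)})$ for small $x$. It is H\"older of every order below one. Take
$$
j=\bigl\lceil e^{N-2\sqrt N}\bigr\rceil\,,\qquad\kappa=1-N^{-1/2}\,,\qquad\eps=\kappa/j\,.
$$
For fixed $k$, Eq.~\eqref{eq:spike modulus} holds when $N$ is large. Let $g\in C_0^\infty(\{|\zeta|<7/5\})$ equal $1$ for $|\zeta|\le4/3$. Let $\vartheta$ be a smooth function that vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$. Define
$$
u=g(\zeta)\,\vartheta(t/\delta)\,W^{-j}/P(\zeta)\,.
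$$
By Eq.~\eqref{eq:spike}, the singularities of $u$ lie in $\Omega$. On the part of its support outside $\Omega$ we have $2\delta\le t\le|P|$. There $\frac12\le|W|\le2$ and $|W^{-j}|=t^\kappa$, and after integration over $\arg W$ the volume element is comparable to $\eps R^2\,dV(\zeta)\,dt/t$. In particular, on $A=B(0,4)\setminus\overline\Omega$ the function $u$ agrees with an element of $C_0^\infty(B(0,3))$.

The region $|\zeta|<\frac12$, $\frac14<t<\frac12$ shows that $\|u\|^2_{L^2(A)}\ge c\,\eps R^2$. The derivative of $g$ contributes to $\|\db u\|^2_{L^2(A)}$ at most
$$
C\eps\sup_{|\zeta|\ge4/3}|P|^{2\kappa-2}\le C\eps\,(4/3)^{-2\sqrt N}\,.
$$
The derivative of $\vartheta(t/\delta)$ is $O(1/\eps)$ and is supported where $2\delta\le t\le3\delta$. It contributes at most
$$
C\eps R^2\,\eps^{-2}\delta^{2\kappa}\int_{|\zeta|<2,\ |P|>\delta}|P|^{-2}\,dV(\zeta)
\le C\eps R^2\,Ne^{-2\sqrt N}\,.
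$$
To bound the integral by $CN$, let $\omega_1,\dots,\omega_N$ be the roots of $P$. Partial fractions give $|P|^{-2}\le N^{-1}\sum_i|\zeta-\omega_i|^{-2}$, and $|\zeta-\omega_i|\ge e^{-3N}$ on the domain of integration.

For fixed $k$, the ratio $\|\db u\|_{L^2(A)}/\|u\|_{L^2(A)}$ therefore tends to zero as $N\to\infty$. Choose $N=N_k$ so that it is less than $1/k$. Then Eq.~\eqref{eq:necessary} fails.
\end{proof}

Our last example shows that some H\"older condition is needed in Theorem~\ref{th:positive}.

\begin{theorem}\label{th:spike2}
Let $\omega$ be a modulus that is not $O(x^\alpha)$ as $x\to0$ for any $\alpha>0$. There are a bounded pseudoconvex domain $\Omega\subset\CC^2$ with boundary of modulus $\omega$, and a $\db$-closed form $f\in C^\infty_{0,1}(\overline\Omega)$, such that $\db u=f$ has no bounded solution.
\end{theorem}

\begin{proof}
For each $k$ there are arbitrarily large $N$ with $\omega(e^{-N})\ge e^{-N/k}$. Take
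$$
j=\bigl\lceil e^{2N/k}\bigr\rceil\,,\qquad \eps=1/(2j)\,,
$$
with $N=N_k\ge k^2$ so large that Eq.~\eqref{eq:spike modulus} holds.

Suppose that every smooth closed form has a bounded solution. Apply the open mapping theorem to the Fr\'echet space of smooth $(0,1)$-forms supported in $\overline{B(0,4)}$ and closed on $\Omega$. It yields $l$ and $K$ such that each of these forms has a solution with $\|u\|_{L^\infty(\Omega)}\le K\|f\|_{C^l}$.

Fix a nonnegative $\chi\in C_0^\infty(\{|\zeta|<\frac12\})$ with integral one, and let $f=\chi(\zeta)W^jd\overline z$ on $\Omega$. By Eq.~\eqref{eq:spike}, $|W^j|\le2$ on the support of $f$ in $\Omega$. Multiplying by a cutoff function of $W^j$, we extend $f$ to $\CC^2$ with
$\|f\|_{C^l}\le C(j/R)^l$.

The corresponding solution $u$ is holomorphic in $W$. Let $U(\zeta)$ be its $j$-th Taylor coefficient in that variable. By Cauchy's estimates,
$$
\partial U/\partial\overline\zeta=R\chi\,,\qquad
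|U|\le\|u\|_{L^\infty}\max\{|P|,\delta\}^{1/2}\,.
$$
With $\omega_1,\dots,\omega_N$ the roots of $P$, the Cauchy--Pompeiu formula gives
$$
\frac R\pi\int\frac\chi P\,dV
=\frac1{2\pi i}\int_{|\zeta|=4/3}\frac UP\,d\zeta-\sum_{\nu=1}^N\frac{U(\omega_\nu)}{P'(\omega_\nu)}\,.
$$
The left hand side has absolute value at least $cR$, since $P$ is close to $-1$ on the support of $\chi$. As $|P'(\omega_\nu)|=N$, the right hand side is bounded by
$$
C\|u\|_{L^\infty}\bigl((4/3)^{-N/2}+e^{-N/2}\bigr)\le C\|u\|_{L^\infty}\,e^{-N/7}\,.
$$
Thus $R_k^{\,l+1}e^{N_k/7}\le CKe^{2lN_k/k}$. Since $N_k\ge k^2$, this is false for large $k$.
\end{proof}

\section{\bf Some open questions}

Theorem~\ref{th:positive} gives smooth solutions for $\alpha>\alpha_0$, and Theorem~\ref{th:spike2} excludes every non-H\"older modulus. We have not closed the gap between them. In the proof of Theorem~\ref{th:positive}, each change of chart multiplies $\log(1/\eps)$ by at least $1/\alpha$, while the weights grow only by the factor $\kappa$.

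\begin{problem}
Determine whether $\db$ is solvable in $C^\infty(\overline\Omega)$ on every bounded pseudoconvex domain with $C^\alpha$ boundary, for every $\alpha>0$.
\end{problem}

The proof of Theorem~\ref{th:main} needs a third variable, to turn the tangent plane along a disc while keeping the disc flat. In two variables, Theorem~\ref{th:spike1} treats only $s=1$ and one particular modulus.

\begin{problem}
Determine whether Theorem~\ref{th:main} holds for $n=2$.
\end{problem}

Finally, the proof of Theorem~\ref{th:twin} rests on one fact: the image of Lebesgue measure under $zw$ has unbounded density at the critical value. For a holomorphic function $P$ of more variables this density may be bounded, as it is for $z_1^2+z_2^2+z_3^2$.

\begin{problem}
Let $P$ have an isolated critical point at the origin, with $P(0)=0$, and let $B$ be a small ball about the origin. Determine whether $\db$ is solvable in $W^1$ on $B\cap\{\re P<0\}$ exactly when the hypersurface $\{P=0\}$ has a rational singularity.
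\end{problem}

\begin{thebibliography}{99}

\bibitem{AG62} A. Andreotti and H. Grauert, {\em Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France {\bf 90} (1962), 193--259.

\bibitem{BC00} B. Berndtsson and Ph. Charpentier, {\em A Sobolev mapping property of the Bergman kernel}, Math. Z. {\bf 235} (2000), 1--10.

\bibitem{BFLS} A. Burchard, J. Flynn, G. Lu and M.-C. Shaw, {\em Extendability and the $\db$ operator on the Hartogs triangle}, Math. Z. {\bf 301} (2022), 2771--2792.

\bibitem{Catlin81} D. Catlin, {\em Necessary conditions for subellipticity and hypoellipticity for the $\db$-Neumann problem on pseudoconvex domains}, Ann. of Math. Stud. {\bf 100}, Princeton Univ. Press, 1981, 93--100.

\bibitem{CH21} D. Chakrabarti and P. S. Harrington, {\em A modified Morrey--Kohn--H\"ormander identity and applications}, arXiv:1811.03715.

\bibitem{CLS18} D. Chakrabarti, C. Laurent-Thi\'ebaut and M.-C. Shaw, {\em On the $L^2$-Dolbeault cohomology of annuli}, Indiana Univ. Math. J. {\bf 67} (2018), 831--857.

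\bibitem{Dufresnoy79} A. Dufresnoy, {\em Sur l'op\'erateur $d''$ et les fonctions diff\'erentiables au sens de Whitney}, Ann. Inst. Fourier {\bf 29} (1979), 229--238.

\bibitem{FS91} J. E. Forn\ae ss and N. Sibony, {\em $L^p$ estimates for $\db$ in $\CC$}, Proc. Sympos. Pure Math. {\bf 52}, Part 3, Amer. Math. Soc., 1991, 129--163.

\bibitem{Harrington08} P. S. Harrington, {\em The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries}, Math. Res. Lett. {\bf 15} (2008), 485--490.

\bibitem{Harrington09} P. S. Harrington, {\em Sobolev estimates for the Cauchy--Riemann complex on $C^1$ pseudoconvex domains}, Math. Z. {\bf 262} (2009), 199--217.

\bibitem{HMT10} S. Hofmann, M. Mitrea and M. Taylor, {\em Singular integrals and elliptic boundary problems on regular Semmes--Kenig--Toro domains}, Int. Math. Res. Not. (2010), 2567--2865.

\bibitem{Hormander65} L. H\"ormander, {\em $L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. {\bf 113} (1965), 89--152.

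\bibitem{JK82} D. Jerison and C. Kenig, {\em Boundary behavior of harmonic functions in non-tangentially accessible domains}, Adv. Math. {\bf 46} (1982), 80--147.

\bibitem{Jones81} P. W. Jones, {\em Quasiconformal mappings and extendability of functions in Sobolev spaces}, Acta Math. {\bf 147} (1981), 71--88.

\bibitem{Kohn73} J. J. Kohn, {\em Global regularity for $\db$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. {\bf 181} (1973), 273--292.

\bibitem{LS13} C. Laurent-Thi\'ebaut and M.-C. Shaw, {\em On the Hausdorff property of some Dolbeault cohomology groups}, Math. Z. {\bf 274} (2013), 1165--1176.

\bibitem{MS99} J. Michel and M.-C. Shaw, {\em The $\db$ problem on domains with piecewise smooth boundaries with applications}, Trans. Amer. Math. Soc. {\bf 351} (1999), 4365--4380.

\bibitem{Moser61} J. Moser, {\em A new technique for the construction of solutions of nonlinear differential equations}, Proc. Nat. Acad. Sci. U.S.A. {\bf 47} (1961), 1824--1831.

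\bibitem{Shaw25} M.-C. Shaw, {\em $L^2$-Sobolev theory for $\db$ on domains in $\mathbf{CP}^n$}, arXiv:2507.19355.

\bibitem{Sibony80} N. Sibony, {\em Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee}, Invent. Math. {\bf 62} (1980), 235--242.

\end{thebibliography}

\end{document}
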